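# The critical temperature of the Ising model is local

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Schramm's locality conjecture for the Ising model, with a power-law rate. If two transitive graphs of degree $D$ both have a phase transition and have isomorphic balls of radius $R$, then their critical inverse temperatures differ by at most $21(D/R)^{1/3}$. This follows from the bound $\chi(\beta)<(21/(\beta_c-\beta))^3$ on the susceptibility, valid on every such graph. We also show that the locality conjecture for random-cluster models, stated by Duminil-Copin and Tassion, fails for every $q>2$. That conjecture is thus decided for all $q\ge2$.

## 1. Introduction

Graphs are simple, connected and locally finite, and are infinite unless stated otherwise. In a vertex-transitive graph we fix a vertex $o$, and write $B_r$ and $\Sigma_r$ for the ball and the sphere of radius $r$ about $o$. We write $G_n\to G$ if, for each $r$, the rooted $r$-balls of $G_n$ and $G$ are isomorphic for all large $n$.

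Let $p_c(G,q)$ be the critical point of the wired random-cluster model. The critical inverse temperature $\beta_c(G)$ of the Ising model satisfies $p_c(G,2)=1-e^{-2\beta_c(G)}$. Schramm conjectured that $p_c(G,1)$ is local [BNP]. Duminil-Copin and Tassion extended his conjecture as follows.

**Conjecture** ([DT2, Conjecture 1]). Fix $q>0$. If $G_n\to G$ are transitive and $p_c(G_n,q)<1$ for all $n$, then $p_c(G_n,q)\to p_c(G,q)$.

### Previous results

Easo and Hutchcroft [EH] proved the case $q=1$, and [Site] treats site percolation. For $q>1$, the best results I know are these.

- The inequality $\liminf p_c(G_n,q)\ge p_c(G,q)$ always holds [DT1, DT2].
- Locality holds for $\mathbb Z^r\times(\mathbb Z/2n\mathbb Z)^{d-r}\to\mathbb Z^d$ when $r\ge3$ and $q\ge 2$ is an integer [DT2].
- For the Ising model, Bodineau [Bo] proved that the critical points of slabs converge to that of $\mathbb Z^d$. Hutchcroft's power-law bounds [H] cover uniformly nonamenable unimodular graphs.

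It is also known that a transitive graph has $\beta_c<\infty$ exactly when its growth is superlinear [DGRSY], and that $\beta_c=O(1/D)$ in that case [HST].

Power-law upper bounds on the Ising susceptibility were known for particular classes of models. Their proofs use exact solvability, the infrared bound [A, AG], the lace expansion [Sa], or nonamenability [H].

### New results

**Theorem 1.** Let $G$ be a transitive graph of degree $D$ with $\beta_c(G)<\infty$.

1. For $0\le\beta<\beta_c(G)$, the susceptibility satisfies
$$\chi(\beta)<\Big(\frac{21}{\beta_c(G)-\beta}\Big)^3 .$$
2. If $H$ is transitive, $\beta_c(H)<\infty$, and $G$ and $H$ have isomorphic rooted balls of radius $R\ge1$, then
$$|\beta_c(G)-\beta_c(H)|\le 21\,(D/R)^{1/3}.$$

The Conjecture is true for $q=2$.

The estimate behind Theorem 1 also applies to long-range models. A *transitive interaction* is a symmetric array $J_{xy}\ge0$ on the vertex set $V$ of a graph, invariant under a transitive group of automorphisms, with $J_{xx}=0$ and $\sum_yJ_{oy}<\infty$. We say that $J$ satisfies $\mathrm I(\kappa,\alpha)$ if
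$$J(\partial A):=\sum_{x\in A,\ y\notin A}J_{xy}\ \ge\ \kappa|A|^\alpha\qquad\text{for every finite }A\subset V .$$

**Theorem 2.** Suppose a transitive interaction satisfies $\mathrm I(\kappa,\alpha)$ with $\kappa>0$ and $\frac12\le\alpha\le1$. Put $\gamma=1+1/\alpha$. Then $\kappa\beta_c<4.2$, and
$$\chi(\beta)\le 141\,\big(\kappa(\beta_c-\beta)\big)^{-\gamma}\qquad(0\le\beta<\beta_c).$$

**Corollary 3.** Let $J,J'$ be summable, translation-invariant, ferromagnetic interactions on $\mathbb Z^d$, $d\ge2$. Suppose that $J_{0u},J_{0v},J'_{0u},J'_{0v}\ge\kappa/4>0$ for some linearly independent $u,v$. Then
$$|\beta_c(J)-\beta_c(J')|\le 9\,\kappa^{-4/3}\Big(\sum_x|J_{0x}-J'_{0x}|\Big)^{1/3}.$$
In particular, the critical points of the finite-range truncations of $J$ converge to $\beta_c(J)$.

No decay rate, lattice symmetry or reflection positivity is assumed here. Our last result shows that $q=2$ is the largest cluster weight at which locality holds.

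**Theorem 4.** The Conjecture is false for every $q>2$.

The values $q\in(0,1)\cup(1,2)$ are not treated. The exponents above are not claimed to be optimal, and better ones are known for the nearest-neighbour model on $\mathbb Z^d$.

### Method

Tang [T] answered a question of Kahn by observing that Kahn's first-hit sum over a cutset is the quantity appearing in the differential inequality of Duminil-Copin and Tassion. It follows that the critical point is where the infimum of these sums stops being zero. To obtain locality, one must find a cutset with a small sum within a radius that is uniform over graphs.

A similar identification holds for the Ising two-point function $\tau$. Its derivative is an average of first-hit terms on the boundary of a random cluster, by (8) below. We bound these terms from below in two ways. With $\mathcal B=\sum_x\tau_{ox}^2$, this gives
$$\chi+\beta\chi'\ge\chi^2/\mathcal B,\qquad\qquad \chi'\ge\chi\,\|\nabla\tau_{o\,\cdot}\|_1 .$$
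The first inequality is strong when $\mathcal B$ is small. By isoperimetry, the second is strong when $\mathcal B$ is large. So $\mathcal B$ can be eliminated without ever being estimated.

The first inequality is a variant of one of Aizenman and Graham [AG], for which we give a cutset proof. The second rests on a case of Ginibre's inequality [Gi], used in the spirit of Lebowitz and Pfister [LPf]. Theorem 4 is a separate argument based on a theorem of Bencs, Borbényi and Csikvári [BBC].

## 2. Notation and standard facts

For finite $\Lambda\subset V$, let $\langle\cdot\rangle_\Lambda$ be the measure on $\{\pm1\}^\Lambda$ with weights $\exp(\beta\sum_{\{x,y\}\subset\Lambda}J_{xy}\sigma_x\sigma_y)$. On a graph, $J$ is the adjacency matrix.

Put $\tau^\Lambda_{xy}=\langle\sigma_x\sigma_y\rangle_\Lambda$ if $x,y\in\Lambda$, and $\tau^\Lambda_{xy}=0$ otherwise. By Griffiths' inequalities, $\tau^\Lambda_{xy}$ lies in $[0,1]$ and is nondecreasing in $\Lambda$, $\beta$ and $J$. Set
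$$\tau_{xy}=\lim_{\Lambda\uparrow V}\tau^\Lambda_{xy},\qquad \chi=\sum_x\tau_{ox},\qquad \mathcal B=\sum_x\tau_{ox}^2\ \ge 1.$$
By transitivity, $\chi$ and $\mathcal B$ do not depend on $o$. As usual, $\beta_c$ is the threshold for spontaneous magnetisation.

The first-hit cutset sum of a finite set $S\ni o$ is
$$\varphi_\beta(S)=\sum_{x\in S,\ y\notin S}\tau^S_{ox}\tanh(\beta J_{xy}).$$

**Sharpness** ([ABF]; in this form [DT1, Section 2]). For a transitive interaction, $\chi(\beta)<\infty$ for all $\beta<\beta_c$, and
$$\beta_c=\sup\{\beta:\ \varphi_\beta(S)<1\text{ for some finite }S\ni o\}.\tag{1}$$
If $\chi(\beta)<\infty$, then $\varphi_\beta(S)\to0$ as $S\uparrow V$, by dominated convergence. Hence $\chi(\beta)<\infty$ implies $\beta\le\beta_c$.

**Simon–Lieb inequality** ([Si, Li]; see [DT1, Lemma 2.7] for this form). If $a\in S\subset\Lambda$ and $c\in\Lambda\setminus S$, then
$$\tau^\Lambda_{ac}\le\sum_{x\in S,\ y\in\Lambda\setminus S}\tau^S_{ax}\tanh(\beta J_{xy})\,\tau^\Lambda_{yc}.\tag{2}$$

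## 3. Two differential inequalities

In this section $\Lambda$ is a fixed finite set and the couplings $J_{xy}\ge 0$ are arbitrary. We write $\tau$ for $\tau^\Lambda$.

**Proposition 5.** Let $\mathcal B_\Lambda=\max_y\sum_c\tau_{yc}^2$. For all $a,b\in\Lambda$,
$$\partial_\beta\tau_{ab}\ \ge\ \sum_{\{x,y\}\subset\Lambda}J_{xy}\,|\tau_{ax}\tau_{by}-\tau_{ay}\tau_{bx}|,\tag{3}$$
$$\mathcal B_\Lambda\,(\tau_{ab}+\beta\,\partial_\beta\tau_{ab})\ \ge\ \sum_{c\in\Lambda}\tau_{ac}\tau_{cb}.\tag{4}$$

We use random currents [GHS, A]. A current $n$ assigns a nonnegative integer to each pair $\{x,y\}\subset\Lambda$. Its weight is $\mathrm{wt}(n)=\prod(\beta J_{xy})^{n_{xy}}/n_{xy}!$. Its source set $\partial n$ consists of the vertices $x$ for which $\sum_yn_{xy}$ is odd. With $Z=\sum_{\partial n=\emptyset}\mathrm{wt}(n)$, define
$$W_A[F]=Z^{-2}\sum_{\partial n_1=A,\ \partial n_2=\emptyset}\mathrm{wt}(n_1)\,\mathrm{wt}(n_2)\,F(n_1+n_2).$$

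Events are identified with their indicators. Connections, and the cluster $C_v$ of a vertex $v$, refer to the pairs on which $n_1+n_2>0$. A word such as $abxy$, used as a source set, denotes the set of vertices occurring in it an odd number of times. This allows the letters to coincide. We write $W^T$ for the same object defined on a subset $T\subset\Lambda$.

We need three properties.

*Parity.* Under $W_A$, every cluster contains an even number of vertices of $A$.

*Switching.* Write $\sigma_A=\prod_{z\in A}\sigma_z$. Then $W_A[1]=\langle\sigma_A\rangle$, and the switching lemma gives
$$\langle\sigma_A\rangle\,\tau_{xy}=W_{A\triangle xy}[x\leftrightarrow y].\tag{5}$$

*Factorisation.* Let $v\in K\subset\Lambda$ and $T=\Lambda\setminus K$. Let $A\subset K$ and $A'\subset T$, and let $F$ depend only on the current inside $T$. Then
$$W_{A\cup A'}[\mathbf 1_{C_v=K}\,F]=W_A[C_v=K]\;W^T_{A'}[F].\tag{6}$$
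Indeed, the event $C_v=K$ forces both currents to vanish between $K$ and $T$, and places no condition on them inside $T$. The sums therefore factor, and $W^T_\emptyset[1]=1$.

For $x\ne y$, define
$$P_{ab}(x,y)=W_{abxy}[a\leftrightarrow x,\ b\leftrightarrow y,\ a\not\leftrightarrow b]\ \ge0 .$$

**Lemma 6.** Let $\mathsf S=\Lambda\setminus C_b$. For all $a,b,c$ and all $x\neq y$:

(i) $\langle\sigma_a\sigma_b\sigma_x\sigma_y\rangle-\tau_{ab}\tau_{xy}=P_{ab}(x,y)+P_{ab}(y,x)$.

(ii) $\tau_{ax}\tau_{by}=P_{ab}(x,y)+W_{abxy}[a,b,x,y\text{ lie in one cluster}]$.

(iii) $W_{bc}[\mathbf 1_{y\notin\mathsf S}\,\tau^{\mathsf S}_{ax}]\le\tau_{yc}\,P_{ab}(x,y)$, with equality when $c=y$.

*Proof.* (i) By (5), the left side equals $W_{abxy}[a\not\leftrightarrow b]$. On this event, parity puts one of $x,y$ in $C_a$ and the other in $C_b$.

(ii) By (5), the left side equals $W_{abxy}[b\leftrightarrow y]$. On this event, parity gives $a\leftrightarrow x$. Now split according to whether $a\leftrightarrow b$.

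(iii) Under $W_{bc}$ we have $c\in C_b$. Sum over the values of $C_b$ that contain $c,y$ and avoid $a,x$. By (6) and parity,
$$W_{bc}[\mathbf 1_{y\notin\mathsf S}\,\tau^{\mathsf S}_{ax}]=W_{axbc}[a\leftrightarrow x,\ b\leftrightarrow c,\ b\leftrightarrow y,\ a\not\leftrightarrow b].$$
Decompose the right side according to $C_a$ instead, and put $\mathsf T=\Lambda\setminus C_a$. For a fixed set $T$ containing $b,c,y$, identity (5) gives $W^T_{bc}[b\leftrightarrow y]=\tau^T_{by}\tau^T_{yc}$. So (6) yields
$$W_{bc}[\mathbf 1_{y\notin\mathsf S}\,\tau^{\mathsf S}_{ax}]=W_{ax}[\tau^{\mathsf T}_{by}\,\tau^{\mathsf T}_{yc}].$$
For $c=y$, these two displays say that
$$W_{by}[\tau^{\mathsf S}_{ax}]=P_{ab}(x,y)=W_{ax}[\tau^{\mathsf T}_{by}].\tag{7}$$
For general $c$, use Griffiths' inequality $\tau^{\mathsf T}_{yc}\le\tau_{yc}$ and then (7). ∎

*Proof of Proposition 5.* By (i) and (7), with sums over ordered pairs,
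$$\partial_\beta\tau_{ab}=\sum_{x,y}J_{xy}P_{ab}(x,y)=\sum_y W_{by}\Big[\sum_{x\in\mathsf S}\tau^{\mathsf S}_{ax}J_{xy}\Big].\tag{8}$$
This expresses the derivative through the first-hit terms of the random cutset $\partial\mathsf S$.

By (ii), $P_{ab}(x,y)-P_{ab}(y,x)=\tau_{ax}\tau_{by}-\tau_{ay}\tau_{bx}$. The sum of two nonnegative numbers is at least the absolute value of their difference, so (8) gives (3).

For (4), fix $c$. Under $W_{bc}$ we have $c\notin\mathsf S$. Applying (2) to the set $\mathsf S$, and using $\tanh t\le t$, gives
$$\tau_{ac}\,\mathbf 1_{a\in\mathsf S}\le\beta\sum_{x,y}J_{xy}\,\mathbf 1_{y\notin\mathsf S}\,\tau^{\mathsf S}_{ax}\,\tau_{yc}.$$
Apply $W_{bc}$ to both sides. By (5), $W_{bc}[a\in\mathsf S]=\tau_{bc}-\tau_{ab}\tau_{ac}$. Using (iii) on the right, we obtain
$$\tau_{ac}\tau_{cb}-\tau_{ab}\tau_{ac}^2\le\beta\sum_{x,y}J_{xy}P_{ab}(x,y)\,\tau_{yc}^2 .$$
Summing over $c$ and using (8) gives (4). ∎

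## 4. Proof of Theorem 2

We return to infinite-volume notation. Replacing $(J,\beta)$ by $(J/\kappa,\kappa\beta)$, we may assume $\kappa=1$.

**Step 1: the infinite-volume limit.** Take finite sets $\Lambda_n\uparrow V$ containing $o$, and put $\chi^n_x=\sum_b\tau^{\Lambda_n}_{xb}$. For $\beta<\beta_c$ we have $\chi^n_x\uparrow\chi<\infty$ for every $x$, and $\mathcal B_{\Lambda_n}\le\mathcal B\le\chi$. Summing (3) and (4) over $b$, with $a=o$, gives
$$(\chi^n_o)'\ge\sum_{\{x,y\}\subset\Lambda_n}J_{xy}\big|\tau^{\Lambda_n}_{ox}\chi^n_y-\tau^{\Lambda_n}_{oy}\chi^n_x\big|,$$
$$\mathcal B\,\big(\chi+\beta(\chi^n_o)'\big)\ge\sum_c\tau^{\Lambda_n}_{oc}\chi^n_c .$$

Let $g=\liminf_n(\chi^n_o)'\ge0$. By Fatou's lemma, $\chi(\beta_2)-\chi(\beta_1)\ge\int_{\beta_1}^{\beta_2}g$ whenever $\beta_1<\beta_2<\beta_c$. Hence the monotone function $\chi$ satisfies $\chi'\ge g$ almost everywhere. Applying Fatou's lemma to the two sums above, we get, for almost every $\beta\in(0,\beta_c)$,
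$$\chi'\ge\chi\sum_{\{x,y\}}J_{xy}|\tau_{ox}-\tau_{oy}|,\qquad\qquad \chi+\beta\chi'\ge\frac{\chi^2}{\mathcal B}.\tag{9}$$
This step does not use unimodularity.

**Step 2: isoperimetry.** For $t>0$ the set $A_t=\{x:\tau_{ox}>t\}$ is finite, because $\chi<\infty$. Therefore
$$\sum_{\{x,y\}}J_{xy}|\tau_{ox}-\tau_{oy}|=\int_0^1J(\partial A_t)\,dt\ge\int_0^1\|\mathbf 1_{A_t}\|_{1/\alpha}\,dt\ge\Big(\sum_x\tau_{ox}^{1/\alpha}\Big)^{\alpha}\ge\mathcal B^\alpha .$$
The first inequality is $\mathrm I(1,\alpha)$ and the second is Minkowski's. The third holds because $\tau_{ox}\le1$ and $1/\alpha\le2$.

**Step 3: eliminating $\mathcal B$.** By (9) and Step 2, $\chi'\ge\chi\mathcal B^\alpha\ge\chi$. The second inequality in (9) then gives $(1+\beta)\chi'\ge\chi^2/\mathcal B$. Raise this to the power $\alpha$ and multiply by $\chi'\ge\chi\mathcal B^\alpha$:
$$(1+\beta)^\alpha(\chi')^{1+\alpha}\ge\chi^{1+2\alpha}.$$
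Since $1/\gamma=\alpha/(1+\alpha)$, this says that $(-\chi^{-1/\gamma})'\ge\gamma^{-1}(1+\beta)^{-1/\gamma}$ almost everywhere. The increment of a nondecreasing function is at least the integral of its derivative. Thus
$$\chi(\beta)^{-1/\gamma}\ge\frac1\gamma\int_\beta^{\beta_c}(1+t)^{-1/\gamma}\,dt\qquad(0\le\beta<\beta_c).\tag{10}$$

At $\beta=0$ the left side is $1$. Hence $\beta_c<\infty$ and $1\ge\alpha\big((1+\beta_c)^{1/(1+\alpha)}-1\big)$. The function $(1+1/\alpha)^{1+\alpha}$ decreases in $\alpha$, so
$$1+\beta_c\le(1+1/\alpha)^{1+\alpha}\le3^{3/2}<5.2 .$$
Finally, (10) gives $\chi(\beta)\le(1+\beta_c)\,\gamma^\gamma(\beta_c-\beta)^{-\gamma}$. Since $2\le\gamma\le3$, the constant is at most $3^{9/2}<141$. ∎

## 5. Proof of Theorem 1

We first need an isoperimetric inequality with a universal constant. Quadratic growth bounds of the following kind are classical, and the uncrossing argument is in the spirit of DeVos and Mohar [DM]. We include a proof to obtain the constants.

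**Lemma 7.** For a transitive graph $G$, the following are equivalent.

(a) $\beta_c(G)<\infty$.

(b) $|B_r|\ge(r+1)(r+2)/2$ for all $r\ge0$.

(c) Every finite set $A$ has at least $\frac14|A|^{1/2}$ boundary edges.

*Proof.* **(a)⇒(b).** Let $N[A]$ be the union of $A$ and its neighbours, and put $h(A)=|N[A]|-|A|$. We have $N[A\cup A']=N[A]\cup N[A']$ and $N[A\cap A']\subset N[A]\cap N[A']$. Hence
$$h(A\cup A')+h(A\cap A')\le h(A)+h(A').$$
Let $k_r$ be the minimum of $h(A)$ over finite sets $A\supset B_r$. It is nondecreasing in $r$. Also $k_0\ge2$, since in an infinite transitive graph every vertex lies on a bi-infinite geodesic.

Suppose that $k_{r+1}=k_r=k$ for some $r$. For each vertex $x$, choose a finite set $A_x\supset B_{r+1}(x)$ with $h(A_x)=k$. List the vertices as $x_1,x_2,\dots$ so that each one after the first has an earlier neighbour. Put $U_n=\bigcup_{i\le n}A_{x_i}$.

The set $U_n\cap A_{x_{n+1}}$ contains $B_r(x_{n+1})$, so its $h$-value is at least $k$. The displayed inequality gives $h(U_{n+1})\le h(U_n)$. Thus the finite sets $U_n$ exhaust $V$, and each has at most $Dk$ boundary edges.

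A subsequence of these edge boundaries is pairwise disjoint. In Bernoulli percolation with any $p<1$, almost surely infinitely many of them are entirely closed. Hence $p_c(G,2)\ge p_c(G,1)=1$, contradicting (a).

So $k_r$ is strictly increasing, and $|\Sigma_{r+1}|=h(B_r)\ge k_r\ge r+2$. Summing gives (b).

**(b)⇒(c).** Suppose first that $G$ is unimodular. The Coulhon–Saloff-Coste inequality ([CS]; [LP, Lemma 10.46]) says that $A$ has at least $|A|/(2\rho)$ boundary edges, where $\rho$ is the least radius with $|B_\rho|\ge2|A|$. By (b), $\rho\le2|A|^{1/2}$, which gives (c).

If $G$ is not unimodular, let $\Gamma=\operatorname{Aut}(G)$. There are then neighbours $x,y$ whose stabilisers satisfy $|\Gamma_xy|\ne|\Gamma_yx|$ [LP, Section 8.2]. Consider the directed graph with arcs $(gx,gy)$, $g\in\Gamma$. Every vertex has out-degree $|\Gamma_xy|$ and in-degree $|\Gamma_yx|$. Summing the difference over $A$ shows that $A$ has at least $|A|$ boundary edges.

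**(c)⇒(a).** This is part of Theorem 2. ∎

**Part 1.** By Lemma 7, Theorem 2 applies with $\kappa=\frac14$ and $\alpha=\frac12$. Then $\gamma=3$, and $141\cdot4^3=9024<21^3$.

**Part 2.** Only vertices of $\Sigma_r$ have neighbours outside $B_r$. Therefore
$$\sum_{r\ge0}\varphi_\beta(B_r)\le D\sum_{r\ge0}\sum_{x\in\Sigma_r}\tau_{ox}=D\chi(\beta).$$
Together with part 1, this gives a uniform, quantitative form of the cutset criterion:
$$\min_{0\le r<R}\varphi_\beta(B_r)<\frac DR\Big(\frac{21}{\beta_c(G)-\beta}\Big)^3\qquad(0\le\beta<\beta_c(G)).\tag{11}$$

Put $\beta=\beta_c(G)-21(D/R)^{1/3}$. We claim that $\beta_c(H)\ge\beta$, and may assume $\beta>0$. By (11), some $r<R$ has $\varphi_\beta(B_r)<1$ in $G$. This number is determined by the rooted graph $B_{r+1}$, so it has the same value in $H$. The claim follows from (1). Exchanging $G$ and $H$ proves part 2.

**The Conjecture for $q=2$.** Suppose $G_n\to G$ and $\beta_c(G_n)<\infty$ for all $n$. Each $G_n$ satisfies condition (b) of Lemma 7, and this condition passes to local limits. Thus $\beta_c(G)<\infty$. For large $n$ the graphs $G_n$ and $G$ have the same degree, so part 2 gives $\beta_c(G_n)\to\beta_c(G)$. ∎

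## 6. Proof of Corollary 3

Each coset of $\mathbb Zu+\mathbb Zv$ carries a copy of the square lattice, in which a set of size $m$ has at least $4\sqrt m$ boundary edges. The square root is subadditive, so both $J$ and $J'$ satisfy $\mathrm I(\kappa,\frac12)$.

Let $\delta=\sum_x|J_{0x}-J'_{0x}|$, which we may assume is positive. Put $\beta=\beta_c(J)-9\kappa^{-4/3}\delta^{1/3}$. By symmetry, it suffices to show that $\beta_c(J')\ge\beta$ when $\beta>0$. Theorem 2 gives
$$\beta\,\delta\,\chi_J(\beta)\le 4.2\cdot141/729<1 .$$

We finish with a standard interpolation. In a finite set $\Lambda$, consider the couplings $J+tK$, where $K=(J'-J)_+$ and $0\le t\le 1$. By Lemma 6(i) and (ii),
$$\partial_t\tau^\Lambda_{ab}=\beta\sum_{x,y}K_{xy}P_{ab}(x,y)\le\beta\sum_{x,y}\tau^\Lambda_{ax}K_{xy}\tau^\Lambda_{yb}.$$
The Lipschitz function $X(t)=\max_a\sum_b\tau^\Lambda_{ab}$ therefore satisfies $X'\le\beta\delta X^2$ almost everywhere. Hence
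$$1/X(1)\ge1/\chi_J(\beta)-\beta\delta>0,$$
uniformly in $\Lambda$. Since $J'\le J+K$, it follows that $\chi_{J'}(\beta)<\infty$. Thus $\beta\le\beta_c(J')$. ∎

## 7. Proof of Theorem 4

Fix $q>2$, and put $s=\sqrt{q-1}>1$ and $w=p/(1-p)$. On a finite graph $H$, the random-cluster measure $\phi_H$ gives weight $w^{|\omega|}q^{k(\omega)}$ to an edge set $\omega$ with $k(\omega)$ components. Let $Z_H(w)$ be the total weight. Write $\phi^0_G$ and $\phi^1_G$ for the free and wired measures on an infinite graph.

We use the standard comparison inequalities and series and parallel laws [Gr], together with three published results.

**(R1)** [BBC, for degree 4.] Let $H_n$ be finite 4-regular graphs with girth tending to infinity. For $0\le w\le s$,
$$|V(H_n)|^{-1}\log Z_{H_n}(w)\to\log\big(q(1+w/q)^2\big).$$
In degree $d$ their threshold is $\frac{q-2}{(q-1)^{1-2/d}-1}-1$, which equals $s$ when $d=4$.

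**(R2)** [Jo.] On an amenable transitive graph, $\phi^0_G=\phi^1_G$ for all but countably many $p$.

**(R3)** [DRT; for the uniformity see DT2, proof of Proposition 1.] For each $p\in(0,1)$ there is $c=c(p,q)>0$ such that every transitive graph $G$ of degree 4 satisfies $\phi^1_G(o\leftrightarrow\infty)\ge c\,(p-p_c(G,q))$.

Let $G_n$ be the standard Cayley graph of the free nilpotent group of step $n$ on two generators. These groups are amenable and residually finite. Free groups are residually nilpotent, so $G_n$ converges to the 4-regular tree $\mathbb T$.

Each group maps onto $\mathbb Z^2$, so $G_n$ satisfies Lemma 7(b). Thus $p_c(G_n,2)<1$, and the comparison inequalities give $p_c(G_n,q)<1$. It remains to prove that
$$p_c(\mathbb T,q)<\frac{s}{1+s}\le\liminf_n p_c(G_n,q).\tag{12}$$

**The first inequality.** We use the usual tree recursion [Hä]. If the two terminals of a finite network are connected with probability $t$, assign it the number $z=1+qt/(1-t)$. This number is multiplicative under parallel composition. Adding one edge in series replaces $z$ by
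$$f(z)=\frac{(1+w)z+q-1}{z+w+q-1},$$
which is increasing in $z$.

The rooted ternary tree of depth $k$ with wired leaves therefore has number $z_k$, where $z_0=\infty$ and $z_{k+1}=f(z_k)^3$. The wired ball of radius $k+1$ in $\mathbb T$ has number $f(z_k)^4\ge z_{k+1}$.

At $w=s$ we have $f(s^2)=s(s+2)/(2s+1)$. Since
$$s(s+2)^3-(2s+1)^3=(s-1)^3(s+1)>0,$$
it follows that $f(s^2)^3>s^2$. By continuity, the same holds for some $w<s$.

For that $w$, induction gives $z_k\ge s^2>1$ for all $k$. So the probability that $o$ is connected to the boundary of the wired ball stays bounded below. These probabilities converge to $\phi^1_{\mathbb T}(o\leftrightarrow\infty)$, which proves the first inequality in (12).

**The second inequality.** Fix $w\in(0,s)$ such that $\phi^0_{G_n}=\phi^1_{G_n}$ for all $n$. By (R2), this excludes only countably many values.

Choose $R_n>n$ so large that the free measure on $B_{R_n}\subset G_n$ gives the event $\{o\leftrightarrow\Sigma_n\}$ probability at least $\phi^0_{G_n}(o\leftrightarrow\infty)-1/n$. By residual finiteness, there is a finite Cayley graph $H_n$ with the same $R_n$-ball as $G_n$. The girth of $H_n$ tends to infinity. Comparison of boundary conditions gives
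$$\phi^1_{G_n}(o\leftrightarrow\infty)\le\phi_{H_n}(o\leftrightarrow\Sigma_r)+1/n\qquad(r\le n).\tag{13}$$

Put $\pi=w/(w+q)$. Since $q=s^2+1>2w$, we have $\pi<1/3$. The function $\log Z_{H_n}$ is convex in $\log w$, so the limit in (R1) may be differentiated. Hence the expected number of open edges under $\phi_{H_n}$ is $(2\pi+o(1))|V(H_n)|$.

The measure $\phi_{H_n}$ dominates Bernoulli($\pi$) percolation, which has $2\pi|V(H_n)|$ open edges on average. In a monotone coupling, the expected number of edges on which the two configurations differ is therefore $o(|V(H_n)|)$. For fixed $r$, they agree on the $r$-ball about a uniformly chosen vertex with probability tending to 1. By transitivity and a union bound over paths,
$$\limsup_n\phi_{H_n}(o\leftrightarrow\Sigma_r)\le4\cdot3^{r-1}\pi^r .$$

Combining this with (13) and letting $r\to\infty$ gives $\phi^1_{G_n}(o\leftrightarrow\infty)\to0$. By (R3), $\liminf_np_c(G_n,q)\ge w/(1+w)$. Letting $w\uparrow s$ completes the proof of (12). ∎

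## References

[A] M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, *Comm. Math. Phys.* 86 (1982).

[ABF] M. Aizenman, D. Barsky, R. Fernández, The phase transition in a general class of Ising-type models is sharp, *J. Stat. Phys.* 47 (1987).

[AG] M. Aizenman, R. Graham, On the renormalized coupling constant and the susceptibility in $\varphi^4_4$ field theory and the Ising model in four dimensions, *Nucl. Phys. B* 225 (1983).

[BBC] F. Bencs, M. Borbényi, P. Csikvári, Random cluster model on regular graphs, *Comm. Math. Phys.* 399 (2023).

[BNP] I. Benjamini, A. Nachmias, Y. Peres, Is the critical percolation probability local?, *Probab. Theory Related Fields* 149 (2011).

[Bo] T. Bodineau, Slab percolation for the Ising model, *Probab. Theory Related Fields* 132 (2005).

[CS] T. Coulhon, L. Saloff-Coste, Isopérimétrie pour les groupes et les variétés, *Rev. Mat. Iberoam.* 9 (1993).

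[DGRSY] H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo, A. Yadin, Existence of phase transition for percolation using the Gaussian free field, *Duke Math. J.* 169 (2020).

[DM] M. DeVos, B. Mohar, Small separations in vertex transitive graphs, *Electron. Notes Discrete Math.* 24 (2006).

[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion, Sharp phase transition for the random-cluster and Potts models via decision trees, *Ann. of Math.* 189 (2019).

[DT1] H. Duminil-Copin, V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, *Comm. Math. Phys.* 343 (2016); correction, 359 (2018).

[DT2] H. Duminil-Copin, V. Tassion, A note on Schramm's locality conjecture for random-cluster models, arXiv:1707.07626.

[EH] P. Easo, T. Hutchcroft, The critical percolation probability is local, arXiv:2310.10983.

[GHS] R. Griffiths, C. Hurst, S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, *J. Math. Phys.* 11 (1970).

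[Gi] J. Ginibre, General formulation of Griffiths' inequalities, *Comm. Math. Phys.* 16 (1970).

[Gr] G. Grimmett, *The Random-Cluster Model*, Springer, 2006.

[Hä] O. Häggström, The random-cluster model on a homogeneous tree, *Probab. Theory Related Fields* 104 (1996).

[H] T. Hutchcroft, Continuity of the Ising phase transition on nonamenable groups, *Comm. Math. Phys.* 404 (2023).

[HST] I. Hartarsky, F. Severo, A. Teixeira, Weighted isoperimetry implies percolation, arXiv:2609.07768.

[Jo] J. Jonasson, The random cluster model on a general graph and a phase transition characterization of nonamenability, *Stochastic Process. Appl.* 79 (1999).

[Li] E. Lieb, A refinement of Simon's correlation inequality, *Comm. Math. Phys.* 77 (1980).

[LP] R. Lyons, Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.

[LPf] J. Lebowitz, C.-E. Pfister, Surface tension and phase coexistence, *Phys. Rev. Lett.* 46 (1981).

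[Sa] A. Sakai, Lace expansion for the Ising model, *Comm. Math. Phys.* 272 (2007).

[Si] B. Simon, Correlation inequalities and the decay of correlations in ferromagnets, *Comm. Math. Phys.* 77 (1980).

[Site] *Locality of Bernoulli site percolation on transitive graphs*, arXiv:2609.07026.

[T] P. Tang, A note on some critical thresholds of Bernoulli percolation, arXiv:2012.01135.
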